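\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\rank}{rank}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
\textbf{\LARGE Exact large deviations for arbitrary convex bodies and the rate function in the asymptotic thin shell condition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Large deviation principles for high-dimensional convex bodies have been obtained one family of bodies at a time. We prove two that apply to all log-concave random vectors and identify the rate function exactly. The first is a dimension-free form of Cram\'er's theorem: in any norm in which a log-concave vector obeys the law of large numbers, the probabilities of arbitrary sets are governed by its Cram\'er transform, at every speed. As a consequence, the mean-field approximation of nonlinear large deviation theory is valid for every log-concave reference measure. The second concerns the asymptotic thin shell condition of Kim, Liao and Ramanan. For isotropic log-concave vectors in $\R^n$ and any speed $o(n)$, we show that the scaled Euclidean norm satisfies a large deviation principle if and only if the tail exponent of the heaviest one-dimensional marginal converges to a nonzero limit $I$. The rate function is then $x\mapsto I(\sqrt{x^2-1})$. This determines the large deviations of random multidimensional projections of any such sequence of bodies.
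\end{abstract}

\noindent{\bf Subject Classification (MSC 2020)}: 60F10; 52A23; 46B06

\section{Introduction}

\subsection{Motivation and context}

Typical projections of an isotropic convex body look Gaussian, but their large deviations depend on the body. Kim, Liao and Ramanan \cite{KLR} showed that much of this dependence passes through one quantity. If $|X^{(n)}|/\sqrt n$ satisfies a large deviation principle (LDP), then so do random projections of $X^{(n)}$ of growing dimension, with explicit rate functions. This hypothesis is their Assumption A. When the rate function has a unique zero, they call it the asymptotic thin shell condition. They verified it for product measures, $\ell_p^n$ balls, superquadratic Orlicz balls and certain Gibbs measures. They asked for further examples, and pointed out the interest of speeds below $n$, which are tied to the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{APT}.

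Each of these verifications uses independence that is present, or hidden, in the measure. The KLS conjecture has since been proved (see \cite{BKL}), but it gives only an upper bound on deviation probabilities, with no information on the true speed or rate function. This article asks what the rate function is when nothing is assumed beyond log-concavity.

\subsection{Contributions and outline of the paper}

Let $\Lambda^*$ be the Cram\'er transform of $X$, which is determined by the one-dimensional marginals of $X$.
\begin{enumerate}
\item {\it Cram\'er's theorem for log-concave vectors (Theorem \ref{th-cramer}, Corollary \ref{cor-ldp}).} For every norm and Borel set $\Gamma$, the exponent $-\log\P(X\in\Gamma)$ equals $\inf_\Gamma\Lambda^*$, up to a factor $1\pm\eps$, an additive constant, and an enlargement of $\Gamma$ by $C\E\|X\|/\eps$. No convexity of $\Gamma$, smoothness or exponential tightness is assumed.
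\item {\it Nonlinear large deviations (Theorem \ref{th-mf}).} The free energy $\log\E e^{f(X)}$ is given by the mean-field formula, with an error controlled by the width of the set of gradients of $f$. The Gibbs measure is close to a mixture of exponential tilts.
\item {\it The thin shell rate function (Theorem \ref{th-shell}, Corollary \ref{cor-proj}).} For isotropic log-concave vectors and every speed $o(n)$, we give a necessary and sufficient condition for Assumption A and compute its rate function. A large deviation of $|X^{(n)}|$ costs exactly as much as the cheapest deviation of a single marginal that would explain it.
\end{enumerate}
We do not identify the rate function of $|X^{(n)}|/\sqrt n$ at speed $n$, where the formula in item 3 is false. Nor do we settle the concentration conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}, which concerns deviations smaller than $\E\|X\|$.

The results are stated in Section \ref{sec-main} and illustrated in Section \ref{sec-ex}. Section \ref{sec-couple} develops a coupling of stochastic localization processes. Section \ref{sec-cramer} proves the results in items 1 and 2, and Section \ref{sec-shell} those in item 3.

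\subsection{Summary of prior work}

Exact rate functions for the Euclidean norm are known for special families, such as those in \cite{KPT,KLR}. For general log-concave vectors, the estimates of Paouris \cite{Pao} and Gu\'edon and Milman \cite{GM} have unspecified constants in the exponent. Brazitikos and Milman \cite{BM} recently obtained the optimal order for deviations below the mean. Zhang \cite{Zha} proved Lata{\l}a's conjecture on weak and strong moments. It gives the tail of any norm up to a constant dilation, and it is an input to our proof.

Nonlinear large deviation theory was initiated by Chatterjee and Dembo \cite{CD} and developed for product measures by Eldan \cite{El18}, Austin \cite{Aus} and Augeri \cite{Aug21}. Augeri \cite{Aug20} also proved an upper bound for general compactly supported measures, with an error given by a covering number in a norm determined by the support.

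One step of our proof is the covering estimate \eqref{cover}. It is equivalent to the generalized dual Sudakov inequality conjectured by Mendelson, Milman and Paouris \cite{MMP}. We know of no published proof, so we give one. Stochastic localization, its covariance normalization, and the idea of driving two localizations by the same noise are due to Eldan \cite{El13}; see also Klartag and Lehec \cite{KL}. Lemma \ref{lem-energy} is a localization analogue of a transport inequality of Cordero-Erausquin \cite{CE}. The passage from translation estimates to packing numbers follows Talagrand's proof of the Gaussian dual Sudakov inequality.

\subsection{Basic definitions and background results}

We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. The letters $C,c,C_1,c_0,\dots$ denote positive universal constants unless stated otherwise. Log-concave measures are assumed to have densities, and \emph{isotropic} means centered with identity covariance. We write $D(\cdot|\cdot)$ for relative entropy, $h$ for differential entropy and $H$ for Shannon entropy. LDPs and good rate functions (GRFs) are as in \cite{DZ}.

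For a log-concave $X\sim\mu$, let
\[
\Lambda(\theta)=\log\E e^{\ip\theta X},\qquad \Lambda^*(y)=\sup_\theta\{\ip\theta y-\Lambda(\theta)\},\qquad d\mu^\theta=e^{\ip\theta x-\Lambda(\theta)}d\mu .
\]
The domain of $\Lambda$ is open, because integrable log-concave functions decay exponentially. Hence each $y$ in the interior of the support is the mean of a tilt $\mu^\theta$, and $\Lambda^*=\infty$ at all other points. If $\nu$ and $\mu^\theta$ both have mean $y$, then
\begin{equation}\label{pyth}
D(\nu|\mu)=\Lambda^*(y)+D(\nu|\mu^\theta).
\end{equation}
In particular, the barycenter $y$ of $\mu(\cdot|A)$ satisfies $\Lambda^*(y)\le-\log\mu(A)$. We use four results from the literature. In each, $X$ is log-concave in $\R^n$.

\begin{theorem}[{\cite[Theorem 1.2]{Let}}]\label{th-let}
If $X$ is isotropic and $G$ is a symmetric matrix, then $\Var\ip{GX}{X}\le8|G|^2$.
\end{theorem}

\begin{theorem}[\cite{Zha}]\label{th-zha}
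For every norm and every $p\ge1$,
\[
(\E\|X\|^p)^{1/p}\le C\Big(\E\|X\|+\sup_{\|\theta\|_*\le1}(\E|\ip\theta X|^p)^{1/p}\Big).
\]
\end{theorem}

\begin{theorem}[\cite{BM}]\label{th-bm}
For each $\delta>0$ there is $c(\delta)>0$ such that $\P(|X|^2\le(1-\delta)n)\le e^{-c(\delta)n}$ for all isotropic $X$.
\end{theorem}

\begin{theorem}[\cite{LS}]\label{th-ls}
For $u>0$ and $\lambda\ge1$, $\P(|X|>\lambda u)\le\P(|X|>u)^{(\lambda+1)/2}$.
\end{theorem}

\section{Main results}\label{sec-main}

\subsection{Results in the Cram\'er regime}

In this subsection and the next, $X\sim\mu$ is a centered log-concave vector in $\R^n$, $\|\cdot\|$ is a seminorm, and $M:=\E\|X\|$. We write $\Gamma_r$ for the set of points at distance at most $r$ from $\Gamma$.

\begin{theorem}\label{th-cramer}
Let $\eps\in(0,1)$ and $r=CM/\eps$. For every Borel set $\Gamma\subset\R^n$,
\begin{align}
\P(X\in\Gamma)&\le C\exp\Big(-(1-\eps)\inf_{\Gamma_r}\Lambda^*\Big),\label{upper}\\
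\P(X\in\Gamma_r)&\ge C^{-1}\exp\Big(-(1+\eps)\inf_{\Gamma}\Lambda^*\Big).\label{lower}
\end{align}
\end{theorem}

Under the law of large numbers, proving an LDP therefore reduces to a deterministic variational problem.

\begin{corollary}\label{cor-ldp}
Let $X_n$ be centered log-concave vectors in seminormed spaces $(\R^{d_n},\|\cdot\|_n)$, with Cram\'er transforms $\Lambda_n^*$, and suppose $\E\|X_n\|_n\to0$. Let $g_n$ be $1$-Lipschitz maps into a metric space $\mathcal Y$, let $s_n\to\infty$, and let $I$ be a GRF on $\mathcal Y$. Then $\{g_n(X_n)\}$ satisfies the LDP at speed $s_n$ with GRF $I$ if and only if, for all closed $F$ and open $G$,
\[
\liminf_{n\to\infty}\frac1{s_n}\inf_{g_n^{-1}(F)}\Lambda_n^*\ge\inf_FI,\qquad
\limsup_{n\to\infty}\frac1{s_n}\inf_{g_n^{-1}(G)}\Lambda_n^*\le\inf_GI .
\]
\end{corollary}

\subsection{Nonlinear large deviations}

Let $f:\R^n\to\R$ be $1$-Lipschitz for $\|\cdot\|$. If $f$ is smooth with bounded gradient, one may take $\|x\|=\sup_z|\ip{\nabla f(z)}x|$. Then $M$ is the width of the set of gradients, measured by $X$ itself.

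\begin{theorem}\label{th-mf}
Let $\eps\in(0,1)$.
\begin{enumerate}
\item We have
\[
\sup\{f-(1+\eps)\Lambda^*\}-C\Big(1+\frac M\eps\Big)\le\log\E e^{f(X)}\le\sup\{f-(1-\eps)\Lambda^*\}+C\Big(1+\frac M\eps\Big).
\]
\item Suppose $\E e^{f(X)}<\infty$ and the Gibbs measure $\nu\propto e^f\mu$ has $D:=D(\nu|\mu)<\infty$. Then $\nu$ is a countable mixture $\sum_jw_j\nu_j$, and there are $\theta_j\in\R^n$, such that
\[
H(w)\le\eps D+C,\qquad \sum_jw_jD(\nu_j|\mu^{\theta_j})\le2\eps D+C\Big(1+\frac M\eps\Big).
\]
\end{enumerate}
\end{theorem}

\subsection{Results in the thin shell regime}

Now let $X^{(n)}$ be isotropic and log-concave in $\R^n$. The vector $X^{(n)}/\sqrt n$ does not tend to zero in the Euclidean norm, so Corollary \ref{cor-ldp} does not apply to it. Fix a speed with $s_n\to\infty$ and $s_n/n\to0$, and define
\begin{equation}\label{Tn}
T_n(a):=-\frac1{s_n}\log\sup_{|\theta|=1}\P\big(\ip\theta{X^{(n)}}\ge a\sqrt n\big),\qquad a>0 .
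\end{equation}
Let $I:[0,\infty)\to[0,\infty]$ be nondecreasing and left-continuous, with $I(0)=0$. We write $T_n\to I$ if $T_n(a)\to I(a)$ at every continuity point $a>0$ of $I$.

\begin{theorem}\label{th-shell}
The sequence $\{|X^{(n)}|/\sqrt n\}$ satisfies an LDP at speed $s_n$ with some GRF $J_X$ if and only if $T_n\to I$ for some $I\not\equiv0$. In that case
\begin{equation}\label{JX}
J_X(x)=\begin{cases}I\big(\sqrt{x^2-1}\big),&x\ge1,\\+\infty,&x<1.\end{cases}
\end{equation}
In particular, the asymptotic thin shell condition holds at speed $s_n$ if and only if $T_n\to I$ with $I>0$ on $(0,\infty)$.
\end{theorem}

Let $\mathbf A_{n,k_n}$ be a Haar-distributed orthonormal $k_n$-frame, independent of $X^{(n)}$. Let $L^n$ be the empirical measure of the coordinates of $\mathbf A_{n,k_n}^TX^{(n)}$. Inserting \eqref{JX} in \cite[Theorems 2.9 and 2.15]{KLR} gives the following.

\begin{corollary}\label{cor-proj}
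Suppose $T_n\to I$ with $I>0$ on $(0,\infty)$, $k_n/s_n\to\infty$ and $k_n/n\to\lambda\in[0,1]$. For $q\in[1,2)$, $\{L^n\}$ satisfies an LDP in the $q$-Wasserstein topology at speed $s_n$. Its GRF equals $I(\sqrt{\sigma^2-1})$ at $\mathcal N(0,\sigma^2)$ for $\sigma\ge1$, and is infinite at all other measures.
\end{corollary}

\begin{remark}
Each sequence supplies its own speed, $s_n:=-\log\sup_{|\theta|=1}\P(\ip\theta{X^{(n)}}\ge\sqrt n)$. If this is $o(n)$, then $T_n(1)=1$. By Helly's selection theorem, Theorem \ref{th-shell} then applies along a subsequence.
\end{remark}

\section{Examples}\label{sec-ex}

\subsection{Projections onto arbitrary frames}

Let $X^{(n)}$ be isotropic and log-concave. Let $A_n$ be any deterministic orthonormal $k_n$-frame, let $q\in[1,\infty)$, and let $b_n\to\infty$. The seminorm $b_n^{-1}k_n^{-1/q}\|A_n^Tx\|_q$ has mean at most $Cq/b_n$. The map sending $x$ to the empirical measure of the coordinates of $A_n^Tx/b_n$ is $1$-Lipschitz from this seminorm to the $q$-Wasserstein metric. So Corollary \ref{cor-ldp} characterizes the quenched LDP for these empirical measures, for all bodies, frames and dimensions $k_n$.

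\subsection{The scope of the hypotheses}

Let $G$ be standard Gaussian in $\R^n$. Taking $X=G$ and $\Gamma=\{|x|\ge\sqrt n\}$ shows that $r$ in \eqref{upper} must be at least of order $M$. For a centered standard exponential variable, $\Lambda^*(y)=y-\log(1+y)$ while $\P(|X-y|\le r)\asymp e^{-y}$ as $y\to\infty$. So \eqref{lower} fails with $\eps=0$, for any fixed $r$. Log-concavity is needed: if $X=G$ with probability $1/n$ and $X=0$ otherwise, then $M\le n^{-1/2}$ and $\Lambda^*(y)\ge|y|^2/2$, yet $\P(|X|\ge\sqrt n/2)\sim1/n$.

For $\ell_p^n$ balls with $p<2$, the rate function found in \cite{KPT} is a multiple of $(x^2-1)^{p/2}$ after isotropic scaling, in agreement with \eqref{JX}. At speed $n$, the Gaussian vector has $I(a)=a^2/2$ but $J_X(x)=(x^2-1)/2-\log x$. So the condition $s_n=o(n)$ cannot be dropped.

\section{Coupled stochastic localizations}\label{sec-couple}

\subsection{Preliminaries}

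Call a probability measure \emph{regular} if its density is $e^{-U}$, with $U$ smooth and $\ell I\le\nabla^2U\le LI$ for some $0<\ell\le L$. A log-concave $\mu$ is approximated by the regular measures
\begin{equation}\label{approx}
d\mu_k\propto e^{-|x|^2/k}\,d\big(\mu*\mathcal N(0,I/k)\big).
\end{equation}
The measures converge weakly, their second moments converge, and their densities converge locally uniformly in the interior of the support.

Let $B$ be a Brownian motion and $P_t$ an adapted matrix process. The \emph{localization of $\alpha$ driven by $(P,B)$} is
\[
d\alpha_t\propto e^{\ip{z_t}x-\ip{Q_tx}x/2}d\alpha,\qquad dz=P\,dB+PP^Ta\,dt,\quad dQ=PP^Tdt,\quad z_0=0,\ Q_0=0,
\]
where $a_t$ and $A_t$ are the mean and covariance of $\alpha_t$. It\^o's formula gives the standard identities \cite{El13}
\begin{gather}
d\alpha_t(x)=\alpha_t(x)\ip{x-a}{P\,dB},\qquad da=AP\,dB,\notag\\
dA=\int(x-a)^{\otimes2}\ip{x-a}{P\,dB}\,\alpha_t(dx)-APP^TA\,dt,\label{ito}\\
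\mathcal I_\alpha(T):=\tfrac12\E\int_0^T\tr(P^TAP)\,dt=h(\alpha)-\E h(\alpha_T).\notag
\end{gather}
For regular $\alpha$, the Cram\'er--Rao and Brascamp--Lieb inequalities give
\begin{equation}\label{BL}
(Q_t+LI)^{-1}\le A_t\le(Q_t+\ell I)^{-1}.
\end{equation}
In every use below, $P$ is bounded on bounded time intervals, and the equations have locally Lipschitz coefficients of linear growth. So solutions exist for all time and have all moments, and the local martingales that appear are martingales. If $\E\tr A_t\to0$, then $a_t$ converges in $L^2$ to a vector with law $\alpha$, whose conditional law given $\mathcal F_t$ is $\alpha_t$.

Let $Z$ be centered and log-concave with $\Cov Z\le I$, and put $K_j=\E[Z_j\,Z\otimes Z]$. Then
\begin{equation}\label{third}
\sum_jK_j^2\le8I .
\end{equation}
Indeed, for a unit vector $v$ let $G=\E[\ip vZ\,Z\otimes Z]$, so that $\sum_j|K_jv|^2=|G|^2$. By Theorem \ref{th-let}, $|G|^2=\Cov(\ip vZ,\ip{GZ}Z)\le\sqrt8\,|G|$.

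\subsection{An energy inequality}

Let $B,\tilde B$ be Brownian motions in one filtration, with cross-variation matrix $O_t\,dt$. Assume that $O_t$ is symmetric, $0\le O_t\le I$, and $O_t=I$ after some deterministic time. Localize $\alpha$ by $(P,B)$ and $\beta$ by $(P,\tilde B)$, and assume $Q_t\ge q(t)I$ for a deterministic $q(t)\to\infty$. Denote the means by $a_t,b_t$, the covariances by $A^\alpha_t,A^\beta_t$, and the limits by $X\sim\alpha$ and $Y\sim\beta$. Put
\[
\Delta=\tfrac12\E\int_0^\infty\tr\big(P^T\Cov(Y-X\mid\mathcal F_t)P\big)dt,\qquad
\mathcal E=\E\int_0^\infty\tr\big(P^TA^\beta P(I-O)\big)dt .
\]

\begin{lemma}\label{lem-energy}
Let $\alpha=e^{-U}dx$ be regular. Suppose that $\beta$ is regular, or that $P=I$ and $\beta$ has a bounded, compactly supported density. Then
\begin{equation}\label{energy}
\E\ip{\nabla U(X)}{Y-X}\ge h(\beta)-h(\alpha)+\Delta-\mathcal E,
\end{equation}
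and consequently
\begin{equation}\label{energy2}
\Delta\le D(\beta|\alpha)+\mathcal E .
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives $g_t:=\int\nabla U\,d\alpha_t=z_t-Q_ta_t$. So $g_0=0$ and $dg=P\,dB-Q\,da$. Let $u=b-a$, and take $T$ so large that $O_t=I$ for $t\ge T$. Computing the cross-variation of $g$ and $u$,
\[
\E\ip{g_T}{u_T}=2\mathcal I_\beta(T)-2\mathcal I_\alpha(T)-\mathcal E-\E\int_0^T\tr(Q\,d[a,u]).
\]
The symmetric part of $2[a,u]$ is $[b]-[a]-[u]$. By \eqref{ito}, the drift of $A^\alpha$ is $-d[a]$. Hence $\E\int_0^T\tr(Q\,d[a])=2\mathcal I_\alpha(T)-\E\tr(Q_TA^\alpha_T)$, and likewise for $b$. With $\Phi(\gamma):=h(\gamma)-\frac12\tr(Q_T\Cov\gamma)$, we obtain
\[
\E\ip{g_T}{u_T}=h(\beta)-h(\alpha)-\mathcal E+\tfrac12\E\int_0^T\tr(Q\,d[u])+\E\big[\Phi(\alpha_T)-\Phi(\beta_T)\big].
\]
Comparison with a Gaussian density gives $\Phi(\beta_T)\le\frac n2\log2\pi-\frac12\log\det Q_T$. The Fisher information matrix of $\alpha_T$ is at most $Q_T+LI$, and $\tr(Q_TA^\alpha_T)\le n$. So Stam's inequality gives $\Phi(\alpha_T)\ge\frac n2\log2\pi-\frac12\log\det(Q_T+LI)$. The last expectation is therefore at least $-\frac n2\log(1+L/q(T))$, which tends to $0$.

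By Fubini's theorem, $\frac12\E\int_0^\infty\tr(Q\,d[u])=\Delta$. Since $g_T\to\nabla U(X)$ and $u_T\to Y-X$ in $L^2$, this proves \eqref{energy}. By convexity, the left side of \eqref{energy} is at most $\E U(Y)-\E U(X)=D(\beta|\alpha)+h(\beta)-h(\alpha)$, which gives \eqref{energy2}.
\end{proof}

The first consequence says that, after a Gaussian observation, a rare event leaves little excess variance.

\begin{lemma}\label{lem-bulk}
Let $\mu$ be log-concave, and let $E$ be a compact subset of the interior of its support with $\mu(E)=e^{-p}$. Let $Y\sim\mu(\cdot|E)$, and let $Z=\sqrt t\,Y+G$ with $G$ an independent standard Gaussian vector. Then
\[
\big(\E|Y-\E[Y|Z]|^2\big)^{1/2}\le(\tr\Cov\mu)^{1/2}+(2p/t)^{1/2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{energy2} with $\alpha=\mu_k$, $\beta=\mu(\cdot|E)$ and $P=O=I$. For this choice, $\beta_t$ is distributed as the conditional law of $Y$ given $Z$. So the left side of the claim is $(\E\tr A_t^\beta)^{1/2}$. The function $t\mapsto\E\tr\Cov(Y-X\mid\mathcal F_t)$ is nonincreasing, so it is at most $2D(\beta|\mu_k)/t$. Also $\E\tr A_t^\alpha\le\tr\Cov\mu_k$. Apply the triangle inequality in $L^2$ and let $k\to\infty$.
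\end{proof}

For positive definite matrices define
\[
\varphi(S):=|S^{1/2}-I|^2,\qquad \chi(R):=|(R-I)(R+I)^{-1}|^2=\chi(R^{-1}).
\]
We will use the following consequence of the Cauchy--Schwarz inequality. If $\Cov X$ and $\Cov Y$ commute, then
\begin{equation}\label{bures}
\tr\Cov(Y-X)\ge|(\Cov Y)^{1/2}-(\Cov X)^{1/2}|^2 .
\end{equation}

\begin{lemma}\label{lem-cov}
If $\alpha,\beta$ are regular with covariances $A^\alpha,A^\beta$, then
\[
\chi\big((A^\alpha)^{-1/2}A^\beta(A^\alpha)^{-1/2}\big)\le136\,D(\beta|\alpha).
\]
\end{lemma}

\begin{proof}
Take $O=I$ and $P=\Sigma^{-1/2}$, where $\Sigma_t=A^\alpha_t+A^\beta_t$. By \eqref{BL}, $Q_t$ grows exponentially. Let $N_t=P(A^\beta_t-A^\alpha_t)P$, so that the left side of the claim is $|N_0|^2$. The matrices $PA^\alpha P$ and $PA^\beta P$ equal $(I\mp N)/2$. So \eqref{bures} and \eqref{energy2} give
\begin{equation}\label{Nint}
\tfrac14\int_0^\infty\E|N_t|^2dt\le\Delta\le D(\beta|\alpha).
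\end{equation}
By \eqref{ito}, the drift of $A^\beta-A^\alpha$ is $-(A^\beta-A^\alpha)$. Put $G=\Sigma_0^{-1/2}N_0\Sigma_0^{-1/2}$ and $G_t=\Sigma_t^{1/2}G\Sigma_t^{1/2}$. Then $\E\tr(G_tN_t)=e^{-t}|N_0|^2$.

The drift of $\Sigma$ is negative semidefinite. Its martingale part is $\Sigma^{1/2}(\sum_jL_j\,dB^j)\Sigma^{1/2}$, where $\sum_jL_j^2\le32I$ by \eqref{third}. So the drift of $|G_t|^2=\tr((G\Sigma_t)^2)$ is at most $\sum_j\tr(G_tL_jG_tL_j)\le32|G_t|^2$. Hence $\E|G_t|^2\le e^{32t}|N_0|^2$, and Cauchy--Schwarz gives $\E|N_t|^2\ge e^{-34t}|N_0|^2$. Insert this in \eqref{Nint}.
\end{proof}

\subsection{The mean gradient of a convex perturbation}

\begin{proposition}\label{prop-force}
Let $\nu$ be regular, let $\psi$ be smooth and convex with bounded Hessian, and let $\rho\propto e^{-\psi}\nu$. Denote the means by $a_\nu,a_\rho$, and put $F=\int\ip{\nabla\psi(x)}{x-a_\rho}\,d\rho\ge0$. Then
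\[
\Big\langle\int\nabla\psi\,d\rho,\ a_\rho-a_\nu\Big\rangle\le C\big(D(\rho|\nu)+F\big).
\]
\end{proposition}

The proof couples $X\sim\rho$ with $Y\sim\nu$ so that $\Cov(\nabla\psi(X),Y)$ is of order $F$. To achieve this, over short time intervals we reproduce the increments of $Y$ by a second localization of $\rho$, and then use the convexity of $\psi$. In the few directions where this cannot be done, $Y$ receives independent noise. The next lemma, proved in Appendix \ref{app}, makes that choice.

\begin{lemma}\label{lem-select}
There is a smooth map from pairs $(S,R)$ of positive definite matrices to symmetric matrices $0\le O\le I$ such that $\|R^{-1}SO\|_{\rm op}\le c_0$ and
\begin{gather}
\tr(I-O)\le\tfrac18\varphi(S)+c_0\chi(R),\label{sel1}\\
\tr(S(I-O))+|SO-I|^2+|R^{-1}SO-I|^2\le c_0\big(\varphi(S)+\chi(R)\big).\label{sel2}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-force}]
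Write $D=D(\rho|\nu)$. Let $\tau>0$ be a universal constant, fixed in Step 2, and let $T$ be a large multiple of $\tau$. Call the intervals $[j\tau,(j+1)\tau]\subset[0,T]$ \emph{blocks}.

\smallskip\noindent{\it Step 1: the processes.}
Let $B,B^\perp$ be independent Brownian motions. We run three localizations.
\begin{itemize}
\item $\rho_t$, with mean $a_t$ and covariance $A_t$, is driven by $(P,B)$, where $P=A_t^{-1/2}$.
\item $\nu_t$, with mean $b_t$ and covariance $A_t^{1/2}S_tA_t^{1/2}$, is driven by $(P,\tilde B)$, where $d\tilde B=O\,dB+(I-O^2)^{1/2}dB^\perp$.
\item On each block, $\rho'_t$ starts from the current value of $\rho_t$ and is driven by $(PW,B)$, where $W=R^{-1}SO$. Its mean is $a_t'$ and its covariance is $A_t^{1/2}R_tA_t^{1/2}$.
\end{itemize}
Here $O=O(S_t,R_t)$ is given by Lemma \ref{lem-select} for $t<T$, and $O=I$ afterwards. The square root of a smooth nonnegative matrix function is locally Lipschitz \cite[Theorem 5.2.3]{SV}. Choose $\ell,L$ valid for both $\rho$ and $\nu$. Then \eqref{BL} gives $\ell e^tI\le Q_t+\ell I\le A_t^{-1}\le Le^tI$. So the system is well posed and Lemma \ref{lem-energy} applies. Let $X=\lim a_t$ and $Y=\lim b_t$. By construction,
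\begin{equation}\label{match}
da'=A^{1/2}SO\,dB,\qquad db=A^{1/2}SO\,dB+A^{1/2}S(I-O^2)^{1/2}dB^\perp .
\end{equation}

\smallskip\noindent{\it Step 2: $\rho'$ stays close to $\rho$.}
Put $\xi=A^{-1/2}(a'-a)$. By It\^o's formula, the drift of $D(\rho_t|\rho_t')$ is
\[
\tfrac12\int|P(x-a)-W^TP(x-a')|^2d\rho_t=\tfrac12|W-I|^2+\tfrac12|W^T\xi|^2 .
\]
We also have $dA=A^{1/2}(\sum_jK_j\,dB^j-I\,dt)A^{1/2}$, with $K_j$ as in \eqref{third}. Hence the drift of $|\xi|^2=\ip{A^{-1}(a'-a)}{a'-a}$ is
\[
|\xi|^2+\sum_j|K_j\xi-(SO-I)e_j|^2\le17|\xi|^2+2|SO-I|^2 .
\]
Lemma \ref{lem-cov} gives $\chi(R_t)\le136D(\rho_t|\rho'_t)$. By Lemma \ref{lem-select}, the function $y(t)=\E[D(\rho_t|\rho_t')+|\xi_t|^2]$ therefore satisfies $y'\le c_1(y+\E\varphi(S_t))$. It vanishes at the start of each block. Apply Gr\"onwall's lemma on each block and sum:
\begin{equation}\label{close}
\E\int_0^T\chi(R_t)\,dt\le136c_1\tau e^{c_1\tau}\mathcal M,\qquad \mathcal M:=\E\int_0^T\varphi(S_t)\,dt<\infty .
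\end{equation}
Fix $\tau$ so that $136c_0c_1\tau e^{c_1\tau}\le1/8$.

\smallskip\noindent{\it Step 3: the independent noise is cheap.}
By \eqref{bures}, $\Delta\ge\mathcal M/2$. Apply \eqref{energy2} with $(\alpha,\beta)=(\nu,\rho)$, and then \eqref{sel1} and \eqref{close}:
\[
\mathcal M/2\le D+\E\int_0^T\tr(I-O)\,dt\le D+\mathcal M/4 .
\]
Thus $\mathcal M\le4D$. By \eqref{sel2}, $\mathcal E:=\E\int_0^T\tr(S(I-O))\,dt\le CD$.

Write $\nu=e^{-V}dx$ and $\vartheta=\nabla\psi(X)$. Inequality \eqref{energy} with $(\alpha,\beta)=(\rho,\nu)$ gives
\[
\E\ip{\nabla V(X)+\vartheta}{Y-X}\ge h(\nu)-h(\rho)-\mathcal E .
\]
By convexity, $\E\ip{\nabla V(X)}{Y-X}\le\E V(Y)-\E V(X)=h(\nu)-h(\rho)-D$. Hence $\E\ip\vartheta{Y-X}\ge-CD$, which rearranges to
\begin{equation}\label{almost}
\ip{\E\vartheta}{a_\rho-a_\nu}\le CD+\E\ip\vartheta{Y-a_\nu}-F .
\end{equation}

\smallskip\noindent{\it Step 4: the covariance of $\vartheta$ and $Y$.}
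The martingale $\E[\vartheta\mid\mathcal F_t]=\int\nabla\psi\,d\rho_t$ is a stochastic integral with respect to $B$ alone. Since $PP^TA=I$, the process $\int\ip{\nabla\psi}{x-a_t}d\rho_t$ has drift equal to minus itself. So $\E\ip\vartheta{X-a_s}=e^{-s}F$.

Let $[s,s']$ be a block, and let $a'$ be the value of $a'_t$ at its end. By \eqref{match} and the convexity of $\psi$,
\[
\E\ip\vartheta{b_{s'}-b_s}=\E\ip\vartheta{a'-a_s}\le\E\psi(a')-\E\psi(X)+\E\ip\vartheta{X-a_s}\le e^{-s}F .
\]
The last step uses Jensen's inequality and the martingale property: $\E\psi(a')\le\E\int\psi\,d\rho'_{s'}=\int\psi\,d\rho$. Summing over the blocks, and using $\E|Y-b_T|^2\le ne^{-T}/\ell$,
\[
\E\ip\vartheta{Y-a_\nu}\le\frac F{1-e^{-\tau}}+\Big(\int|\nabla\psi|^2d\rho\Big)^{1/2}\Big(\frac{ne^{-T}}\ell\Big)^{1/2}.
\]
Insert this in \eqref{almost} and let $T\to\infty$.
\end{proof}

\section{Proofs in the Cram\'er regime}\label{sec-cramer}

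\subsection{The cost of a translation}

\begin{lemma}\label{lem-shift}
Let $\mu$ be symmetric and log-concave, let $\|\cdot\|$ be a norm, and put $m(y)=-\log\int e^{-\|x-y\|}d\mu(x)$. Then $m(y/4)\le C(m(0)+\Lambda^*(y))$ for all $y$.
\end{lemma}

\begin{proof}
Let $p=\Lambda^*(y)<\infty$, and let $\mu^\theta$ be the tilt with mean $y$. The measure $\mu^\theta*\mathcal N(0,I/k)$ also has mean $y$. By data processing, its entropy relative to $\mu_k$ of \eqref{approx} is at most $p+O(1/k)$. So we may assume that $\mu$ is regular.

We may also replace $\|\cdot\|$ in the definition of $m$ by its convolution $\psi$ with a narrow centered Gaussian. This function is smooth and convex with bounded Hessian. It satisfies $\psi\ge\|\cdot\|$ and $|\ip{\nabla\psi}u|\le\|u\|$.

Let $z=y/2$, and let $\nu=\mu^\eta$ be the tilt with mean $z$, so that $\eta=\nabla\Lambda^*(z)$. By convexity of $\Lambda^*$, we have $\Lambda(\eta)\le\ip\eta z\le p$. Fix $v\in\R^n$, put $\rho\propto e^{-\psi(\cdot-v)}\mu$, and write $m=m(v)$. Then
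\[
m=D(\rho|\mu)+\int\psi(x-v)\,d\rho,\qquad \nabla m(v)=-\int\nabla\psi(x-v)\,d\rho .
\]
It follows that $\|a_\rho-v\|\le m$ and $\int\ip{\nabla\psi(x-v)}{x-a_\rho}d\rho\le2m$. Since $\Lambda$ is even, $|\ip\eta{a_\rho}|\le\Lambda(\eta)+D(\rho|\mu)\le p+m$. Therefore
\[
D(\rho|\nu)=D(\rho|\mu)-\ip\eta{a_\rho}+\Lambda(\eta)\le2(m+p).
\]
Apply Proposition \ref{prop-force} to $\nu$ and the function $\psi(x-v)+\ip\eta x$. It gives
\[
\ip{\nabla m(v)}{z-a_\rho}\le C(m+p)+\ip\eta{z-a_\rho}\le(C+2)(m+p).
\]
Also $\ip{\nabla m(v)}{a_\rho-v}\le\|a_\rho-v\|\le m$. Adding these and taking $v=sz$ with $0\le s\le1/2$, we get $\frac d{ds}m(sz)\le2(C+3)(m(sz)+p)$. Gr\"onwall's lemma completes the proof.
\end{proof}

\subsection{A partition of bounded R\'enyi entropy}

\begin{proposition}\label{prop-part}
Let $X\sim\mu$ be centered and log-concave, let $\|\cdot\|$ be a seminorm, and let $M=\E\|X\|$. For each $\alpha\in(0,1)$ there is a countable family of disjoint Borel sets $A_j$, of total mass one, such that
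\[
\operatorname{diam}A_j\le CM/\alpha,\qquad\sum_j\mu(A_j)^\alpha\le C .
\]
\end{proposition}

\begin{proof}
The case $M=0$ is trivial. Otherwise, adding a small multiple of $|\cdot|$ lets us assume that $\|\cdot\|$ is a norm. Let $K$ be its unit ball. Let $\tilde X=X-X'$, with $X'$ an independent copy of $X$. For $p\ge1$ put $L_p=\{\Lambda^*_{\tilde X}\le p\}$. This is a symmetric convex body, and $L_{\lambda p}\subset\lambda L_p$ for $\lambda\ge1$.

Apply Lemma \ref{lem-shift} to $\tilde X$ and the norm $p\|\cdot\|/(2M)$. Jensen's inequality gives $m(0)\le p$, so $m(y/4)\le C'p$ for $y\in L_p$. Hence
\[
\P\big(\|\tilde X-y/4\|\le2(C'+1)M\big)\ge e^{-C'p}-e^{-(C'+1)p}\ge\tfrac12e^{-C'p}.
\]
For points $y$ at mutual distances greater than $16(C'+1)M$, these events are disjoint. Taking a maximal such set of points, we find a constant $C_1\ge1$ such that
\begin{equation}\label{cover}
L_p\ \text{is covered by at most }e^{C_1p}\text{ translates of }C_1MK .
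\end{equation}

Next, fix $\theta\ne0$ and let $k=\max_{y\in L_p}\ip\theta y$. We claim that $\P(\ip\theta{\tilde X}>sk)\le e^{-sp}$ for $s\ge1$. Otherwise, the conditional mean $y$ of $\tilde X$ on this event would satisfy $y/s\in L_p$ and $\ip\theta{y/s}>k$. Integrating the tail, and using the symmetry of $\tilde X$ and Jensen's inequality,
\[
\E|\ip\theta X|^p\le\E|\ip\theta{\tilde X}|^p\le k^p(1+2pe^{-p})\le(2k)^p .
\]
Consider the norm with unit ball $MK+L_p$. Its mean under $\mu$ is at most $1$, and its weak $p$-th moment is at most $2$. Theorem \ref{th-zha} and Markov's inequality give
\begin{equation}\label{trap}
\P\big(X\notin C_2(MK+L_p)\big)\le e^{-p}.
\end{equation}

Let $\lambda=2C_1/\alpha$, and put $U_p=C_2(MK+\lambda L_p)$ for integers $p\ge1$, with $U_0=\varnothing$. By \eqref{trap} at level $\lambda p$, we have $\mu(U_p^c)\le e^{-\lambda p}$. By \eqref{cover}, $U_p\setminus U_{p-1}$ splits into at most $e^{C_1p}$ Borel sets of diameter at most $CM/\alpha$. Each of them has mass at most $e^{-\lambda(p-1)}$. Taking all these sets as the $A_j$,
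\[
\sum_j\mu(A_j)^\alpha\le\sum_{p\ge1}e^{C_1p-2C_1(p-1)}\le C.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{th-cramer} and \ref{th-mf} and Corollary \ref{cor-ldp}}

Take the partition of Proposition \ref{prop-part} with $\alpha=\eps/2$, and discard null sets. Let $r=CM/\eps$ bound the diameters, and put $\ell_j=-\log\mu(A_j)$. The barycenter of any probability measure on $A_j$ is within distance $r$ of every point of $A_j$. Let $x_j$ be the barycenter of $\mu(\cdot|A_j)$. By \eqref{pyth},
\begin{equation}\label{cell}
\mu(A_j)\le\mu(A_j)^\alpha e^{-(1-\eps)\Lambda^*(x_j)} .
\end{equation}
Suppose $D(\nu|\mu)<\infty$, and put $w_j=\nu(A_j)$. The Donsker--Varadhan inequality, applied to the function equal to $(1-\alpha)\ell_j$ on $A_j$, gives
\begin{equation}\label{DV}
(1-\alpha)\sum_jw_j\ell_j\le D(\nu|\mu)+\log\sum_j\mu(A_j)^\alpha\le D(\nu|\mu)+\log C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th-cramer}]
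If $A_j$ meets $\Gamma$, then $x_j\in\Gamma_r$. Summing \eqref{cell} over such $j$ proves \eqref{upper}.

For \eqref{lower}, let $y\in\Gamma$ with $\Lambda^*(y)<\infty$, and let $\nu$ be the tilt with mean $y$. Let $y_j$ be the barycenter of $\nu(\cdot|A_j)$, so that $y=\sum_jw_jy_j$. The function $\phi(v)=-\log\P(\|X-v\|\le r)$ is lower semicontinuous, and it is convex by Pr\'ekopa's theorem. Moreover $\phi(y_j)\le\ell_j$. Jensen's inequality and \eqref{DV} give
\[
\phi(y)\le\sum_jw_j\ell_j\le(1+\eps)\Lambda^*(y)+2\log C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ldp}]
Fix $\eps,\delta>0$. For large $n$, the radius $r$ in Theorem \ref{th-cramer} is less than $\delta$, and $(g_n^{-1}\Gamma)_r\subset g_n^{-1}(\Gamma_\delta)$. Since $I$ is good, $\inf_{F_\delta}I\uparrow\inf_FI$ as $\delta\downarrow0$ for closed $F$ \cite[Lemma 4.1.6]{DZ}.

Assume the two variational bounds. The LDP upper bound follows from \eqref{upper} applied to $F$. The lower bound follows from \eqref{lower} applied to small balls inside $G$. Conversely, assume the LDP. Then \eqref{lower} applied to $F$ gives the first variational bound, and \eqref{upper} applied to small balls inside $G$ gives the second. In each case let $n\to\infty$ and then $\eps,\delta\to0$.
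\end{proof}

\begin{proof}[Proof of Theorem \ref{th-mf}]
We have $\E e^{f(X)}\le\sum_j\mu(A_j)e^{f(x_j)+r}$, and \eqref{cell} gives the upper bound in part 1. The lower bound follows from \eqref{lower} and $\E e^{f(X)}\ge e^{f(y)-r}\P(\|X-y\|\le r)$.

For part 2, let $\nu_j=\nu(\cdot|A_j)$, let $y_j$ be its mean, and let $\mu^{\theta_j}$ be the tilt with the same mean. Gibbs' inequality and \eqref{DV} give $H(w)\le\alpha\sum_jw_j\ell_j+\log C\le\eps D+C$. Next,
\[
\log\E e^{f(X)}=\int f\,d\nu-D\le\sum_jw_jf(y_j)+r-D .
\]
Average the lower bound of part 1 over the points $y_j$, and compare. This yields
\[
D\le(1+\eps)\sum_jw_j\Lambda^*(y_j)+C(1+M/\eps).
\]
Finally, $\sum_jw_jD(\nu_j|\mu)=D+H(w)$. By \eqref{pyth},
\[
\sum_jw_jD(\nu_j|\mu^{\theta_j})=D+H(w)-\sum_jw_j\Lambda^*(y_j)\le2\eps D+C(1+M/\eps).\qedhere
\]
\end{proof}

\section{Proofs in the thin shell regime}\label{sec-shell}

Write $X=X^{(n)}\sim\mu$. By Theorem \ref{th-let}, $|X|/\sqrt n\to1$ in $L^2$. The first lemma shows that the law of large numbers holds in any norm defined by subexponentially many directions.

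\begin{lemma}\label{lem-few}
Let $u_1,\dots,u_{m}$ be unit vectors in $\R^n$, with $\log m=o(n)$. Then $\E\max_j|\ip{u_j}X|=o(\sqrt n)$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Suppose $|\ip{u_j}X|\ge\delta\sqrt n$ and $|X|^2\le(1+\delta^2/2)n$. Then the projection of $X$ onto $u_j^\perp$ has squared norm at most $(1-\delta^2/2)n$. That projection is isotropic and log-concave in $u_j^\perp$. By Theorem \ref{th-bm}, the event has probability at most $e^{-c(\delta)n}$ for large $n$. A union bound shows that $\max_j|\ip{u_j}X|/\sqrt n\to0$ in probability. This variable is at most $|X|/\sqrt n$, so it also converges in mean.
\end{proof}

Define the tail exponent of the norm by
\[
R_n(a):=-\frac1{s_n}\log\P\big(|X|^2\ge(1+a^2)n\big).
\]

\begin{proposition}\label{prop-one}
For $0<a<b$ and $\kappa<\infty$,
\[
T_n(b)\wedge\kappa\ge R_n(a)\wedge\kappa-o(1),\qquad R_n(b)\wedge\kappa\ge T_n(a)\wedge\kappa-o(1).
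\]
\end{proposition}

\begin{proof}
Theorem \ref{th-bm}, applied to the projection onto $\theta^\perp$, gives
\[
\P(|X|^2\ge(1+a^2)n)\ge\P(\ip\theta X\ge b\sqrt n)-e^{-cn},
\]
with $c=c(a,b)>0$. Since $s_n=o(n)$, the first inequality follows.

For the second, it suffices to consider $n$ with $R_n(b)\le\kappa$. In the rest of the proof, $c$ may depend on $a$ and $b$. Fix $a'\in(a,b)$.

\smallskip\noindent{\it Step 1: the excess length is visible in a weak observation.}
Put $\sigma=1+b^2$. By Theorem \ref{th-ls}, for large $n$ there is a compact set $E\subset\{\sigma n\le|x|^2\le4\sigma n\}$, in the interior of the support, with
\[
p:=-\log\mu(E)\le s_nR_n(b)+\log4=o(n).
\]
Let $Y\sim\mu(\cdot|E)$ and $t=\sqrt{(p+1)/n}$. Let $Z=\sqrt t\,Y+G$ and $\hat Y=\E[Y|Z]$. Since $p/t=o(n)$, Lemma \ref{lem-bulk} gives $\E|Y-\hat Y|^2\le n+o(n)$. Hence $\E|\hat Y|^2\ge(b^2-o(1))n$.

Let $U=\hat Y/|\hat Y|$, with $U=e_1$ if $\hat Y=0$. For large $n$,
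\[
\E\big[|\hat Y|(\ip UY-a'\sqrt n)\big]=\E|\hat Y|^2-a'\sqrt n\,\E|\hat Y|\ge cn .
\]
The integrand is at most $4\sigma n$. So $\P(\ip UY\ge a'\sqrt n)\ge c_*$ for some $c_*=c_*(a',b)>0$.

\smallskip\noindent{\it Step 2: few directions suffice.}
The mutual information $\iota$ of $U$ and $Y$ is at most that of $Z$ and $Y$. So $\iota\le t\,\E|Y|^2/2=o(n)$. Let $k=2(\iota+\log2)/c_*$ and $g(y)=\P(\ip Uy\ge a'\sqrt n)$. The event
\[
\{\ip UY\ge a'\sqrt n,\ g(Y)<e^{-k}\}
\]
has probability at most $e^{-k}$ under the product of the laws of $U$ and $Y$. By the entropy inequality, its probability under the joint law is at most $(\iota+\log2)/k=c_*/2$. Thus $\P(g(Y)\ge e^{-k})\ge c_*/2$.

Draw $m=\lceil e^k\rceil$ independent copies of $U$, independently of $Y$. With probability at least $(1-e^{-1})c_*/2\ge c_*/4$, one of them has inner product at least $a'\sqrt n$ with $Y$. So there are fixed unit vectors $u_1,\dots,u_m$, with $\log m=o(n)$, for which the seminorm $\|x\|:=\max_j|\ip{u_j}x|$ satisfies
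\begin{equation}\label{caught}
\P(\|X\|\ge a'\sqrt n)\ge\tfrac14c_*\,\mu(E)\ge c\,e^{-s_nR_n(b)} .
\end{equation}

\smallskip\noindent{\it Step 3: one direction suffices.}
Fix $\eps\in(0,1)$. By Lemma \ref{lem-few}, $r:=C\E\|X\|/\eps=o(\sqrt n)$. Let $\Theta=\inf\{\Lambda^*(y):\|y\|\ge a'\sqrt n-r\}$. By \eqref{upper} and \eqref{caught},
\[
(1-\eps)\Theta\le s_nR_n(b)+O(1).
\]
If $\|y\|\ge a'\sqrt n-r$, then $\ip uy\ge a'\sqrt n-r$ for some unit vector $u$. Apply \eqref{lower} with $\Gamma=\{y\}$ and the seminorm $|\ip u\cdot|$, whose mean is at most $1$. For large $n$ this gives $\P(\ip uX\ge a\sqrt n)\ge C^{-1}e^{-(1+\eps)\Lambda^*(y)}$. Hence
\[
s_nT_n(a)\le(1+\eps)\Theta+O(1).
\]
Combining the two bounds, $T_n(a)\le\frac{1+\eps}{1-\eps}R_n(b)+o(1)$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-shell}]
By Proposition \ref{prop-one} and monotonicity, $T_n\to I$ if and only if $R_n\to I$.

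Suppose $R_n\to I\not\equiv0$, and define $J_X$ by \eqref{JX}. Theorem \ref{th-ls} shows that $I(a)\to\infty$ as $a\to\infty$, so $J_X$ is a GRF. By Theorem \ref{th-bm}, each interval $[0,1-\delta]$ has superexponentially small probability at speed $s_n$. For $x>1$, left-continuity gives $\liminf_nR_n(\sqrt{x^2-1})\ge J_X(x)$. These two facts give the upper bound for closed sets.

The lower bound at $x=1$ follows from $|X|/\sqrt n\to1$. For $1<x'<x$, Theorem \ref{th-ls} gives, for large $n$,
\[
\P(x'<|X|/\sqrt n\le x)\ge\tfrac12\P(|X|/\sqrt n>x').
\]
Also $\limsup_nR_n(\sqrt{x'^2-1})\le J_X(x)$. This proves the lower bound at $x$.

Conversely, suppose the LDP holds with some GRF $J$. Put $I(a)=\inf\{J(x):x\ge\sqrt{1+a^2}\}$. Since $J$ is good and $J(1)=0$, the function $I$ is nondecreasing and left-continuous, vanishes at $0$, and tends to infinity. The LDP bounds give $R_n\to I$. By the first part and the uniqueness of rate functions, $J$ is given by \eqref{JX}.
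\end{proof}

\appendix
\section{Proof of Lemma \ref{lem-select}}\label{app}

For fixed $(S,R)$, all the conditions are convex in $O$. By a partition of unity, it suffices to show that every pair $(S,R)$ has a neighborhood on which one constant matrix $O$ satisfies them.

Let $\Pi_S$ be the spectral projection of $S$ on $(0,16]$, and let $\Pi_R$ be that of $R$ on $[1/2,\infty)$. Let $\Pi$ be the orthogonal projection onto
\[
\{v\in\operatorname{ran}\Pi_S:Sv\in\operatorname{ran}\Pi_R\}.
\]
Write $\varphi=\varphi(S)$ and $\chi=\chi(R)$. Counting eigenvalues,
\[
\rank(I-\Pi_S)\le\varphi/9,\qquad\rank(\Pi_S-\Pi)\le\rank(I-\Pi_R)\le9\chi .
\]
Therefore
\[
\tr(I-\Pi)\le\varphi/9+9\chi,\qquad\tr(S(I-\Pi))\le\tfrac{16}9\varphi+144\chi,
\]
and
\[
|S\Pi-I|\le|(S-I)\Pi_S|+|I-\Pi|\le5\sqrt\varphi+\sqrt{\varphi/9+9\chi}.
\]
Since $S\Pi=\Pi_RS\Pi$ and $\|S\Pi\|_{\rm op}\le16$, we also have
\[
\|R^{-1}S\Pi\|_{\rm op}\le32,\qquad|R^{-1}S\Pi-S\Pi|\le16|(R^{-1}-I)\Pi_R|\le48\sqrt\chi .
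\]
So $O=\Pi$ satisfies the conditions for a large universal $c_0$. If $(S,R)\ne(I,I)$, it satisfies them strictly, and hence also on a neighborhood of $(S,R)$. Near $(I,I)$ we have $\Pi=I$, so $O=I$ works there. \qed

\end{document}
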